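\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{dsfont}
\usepackage[title]{appendix}
\usepackage[textwidth=500pt,textheight=650pt,centering]{geometry}

\title{Weakly self-avoiding walk with isotropic steps\\ is not mean-field in dimensions two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}
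\maketitle

\begin{abstract}
The partition function $c_n$ of an $n$-step weakly or strictly self-avoiding walk is predicted to grow like $n^{\gamma-1}\mu^n$, with $\gamma>1$ in dimensions two and three. Submultiplicativity gives only $c_n\ge\mu^n$. We consider the walk in $\R^d$ whose steps are uniform on the unit sphere, at any repelling strength, including the strictly self-avoiding case. For $d=2$ we prove that $c_n\ge n^{\kappa}\mu^n$ for some $\kappa>0$ and all large $n$, so $\gamma>1$. For $d=3$ we prove that $c_n/\mu^n$ is unbounded. Neither result needs integrability or an assumption on other exponents. The proof uses the mutual information between past and future, the connectedness of the rotation group, and integral geometry.
\end{abstract}

\section{Introduction}
Weakly self-avoiding walk (WSAW) gives each random walk path a penalty for every self-intersection. Its partition function $c_n$ is submultiplicative. Hence the connective constant $\mu=\lim c_n^{1/n}$ exists and $c_n\ge\mu^n$, as Hammersley and Morton \cite{HM} observed in 1954. The basic prediction about the model is that $c_n$ is of order $n^{\gamma-1}\mu^n$, where $\gamma$ depends only on the dimension. The mean-field value is $\gamma=1$.

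In dimension one, Greven and den Hollander \cite{GH} proved that the walk escapes linearly. Liu proved that the speed is strictly increasing in the repelling strength, first in continuous time \cite{Liu24} and then in discrete time \cite{Liu26}. The first of these papers also shows that $\gamma=1$ at every strength. In dimensions $d\ge5$, the value $\gamma=1$ was proved by Brydges and Spencer \cite{BS} for weak repulsion and by Hara and Slade \cite{HS} for the strictly self-avoiding walk. See \cite{ABR} for a weakly self-avoiding walk in continuous space, and \cite{DMPS} for a recent approach. In dimension four there is a logarithmic correction at weak coupling \cite{BBS}.

In dimensions two and three the predicted values are $\gamma=43/32$ \cite{Nienhuis} and $\gamma\approx1.157$ \cite{Clisby}. Work on these dimensions includes upper bounds on $c_n$ (see \cite{MS}, and \cite{Lu} for a recent one on $\Z^2$) and sub-ballisticity \cite{DCH}. On the hexagonal lattice there is an exact identity for the strictly self-avoiding walk \cite{DCS}. No such identity is known at general repelling strength or in three dimensions, and there we know of no proof that $c_n/\mu^n$ is even unbounded.

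In this paper, we prove such lower bounds for the walk with isotropic steps, which is the freely jointed chain with excluded volume of polymer physics. We use invariance under all rotations in an essential way, so the results do not cover the lattice models.

\subsection{The isotropic WSAW model and main results}
Let $\sigma$ be the uniform probability measure on the unit sphere of $\R^d$. A walk has unit steps $\xi_i$ and positions $X_i$, with $X_0=0$ and $X_i-X_{i-1}=\xi_i$. We write
\[
\xi(s,t]=(\xi_{s+1},\dots,\xi_t),\qquad X[s,t]=(X_s,\dots,X_t).
\]
We use two notions of self-intersection. A time interval $(i,j]$ is a \emph{contact}
\begin{itemize}
\item in the \emph{bead model} with range $r\in(0,1]$, if $|X_j-X_i|<r$;
\item in the \emph{crossing model} ($d=2$ only), if the segments $[X_i,X_{i+1}]$ and $[X_{j-1},X_j]$ cross transversally at interior points. For this model we put $r=1$.
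\end{itemize}
Let $\Nc_n$ be the number of contacts in $(0,n]$, and let $g\in(0,\infty]$ be the repelling strength. With the convention $\infty\cdot0=0$, define
\begin{equation}
c_n=\int e^{-g\Nc_n}\,d\sigma^{n},\qquad \mu=\lim_{n\to\infty}c_n^{1/n},\qquad a_n=\frac{c_n}{\mu^n}\ge1 .
\end{equation}
A walk whose steps stay in a narrow cone has no contacts, so $\mu>0$. The case $g=\infty$ is the self-avoiding chain of hard spheres, or the planar random flight conditioned not to cross itself.

Our first theorem says that $\gamma>1$ in the plane.

\begin{theorem}\label{thm:2}
Let $d=2$. There are $c>0$ and $n_0$, depending only on $r$, such that for both models and every $g\in(0,\infty]$,
\begin{equation}
c_n\ge n^{\kappa}\mu^n\quad(n\ge n_0),\qquad \kappa=c\min\{g,1\}.
\end{equation}
\end{theorem}

Our second theorem rules out mean-field growth in space. It is weaker than the predicted inequality $\gamma>1$, which remains open for $d=3$.

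\begin{theorem}\label{thm:3}
Let $d=3$. For the bead model with any $r\in(0,1]$ and any $g\in(0,\infty]$,
\begin{equation}
\limsup_{n\to\infty}\frac{c_n}{\mu^n}=\infty .
\end{equation}
\end{theorem}

Let $\chi(z)=\sum_nc_nz^n$ be the susceptibility and let $z_c=1/\mu$. When $g=\infty$, the ratio $c_{2n}/c_n^2$ is the probability that two independent $n$-step self-avoiding walks from the origin join to form a self-avoiding walk.

\begin{corollary}
For $d=2$ there is $c'>0$ with $\chi(z)\ge c'(z_c-z)^{-1-\kappa}$ for $z\in(0,z_c)$. For $d=3$, $(z_c-z)\chi(z)$ is unbounded as $z\uparrow z_c$. In both dimensions, $\inf_n c_{2n}/c_n^2=0$.
\end{corollary}

\begin{proof}
The first claim follows by summation. If $(z_c-z)\chi(z)$ were bounded, then $\sum_{k\le n}a_k\le C(n+1)$. Some $k$ would then have $a_k+a_{n-k}\le2C$, giving $a_n\le C^2$. Finally, suppose $a_{2n}\ge\delta a_n^2$ for all $n$, and pick $n$ with $\delta a_n>1$. Then $\delta a_{2^jn}\ge(\delta a_n)^{2^j}$, which contradicts $a_n^{1/n}\to1$.
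\end{proof}

The main idea is as follows. For a stationary version of the walk, $\log a_n$ bounds the mutual information between the past and the next $n$ steps, as well as the number of contacts between them. If little information is gained over a range of scales, then the past cannot remember an orientation at those scales, because the rotation group is connected. The law of the walk is then almost invariant under the pivot moves familiar from simulation \cite{MSo}. In the plane, pivots force contacts. In space they do so only if the walk has size less than $n^{2/3}$, and we prove such a bound by a separate argument.

Several ingredients have precedents. Bounded relative entropy restores symmetry in \cite{BLP}. The function $\Xi$ below comes from the entropy method of Avez, Kaimanovich and Vershik \cite{KV}. Scales are chosen as in the entropy decrement argument of \cite{Tao}. The relation between avoidance probabilities and the volume of a difference of two ranges is modelled on simple random walk \cite{Lawler}.

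The paper is arranged as follows. In Section~\ref{sec:pivot}, we construct the stationary walk and prove its pivot invariance. In Section~\ref{sec:2}, we prove Theorem~\ref{thm:2}. In Section~\ref{sec:3}, we prove Theorem~\ref{thm:3} from two incompatible bounds on the size of the walk. Three elementary lemmas are collected in Appendix~\ref{app}.

\section{Stationary walk and pivot invariance}\label{sec:pivot}
In this section, $d\in\{2,3\}$. We write $D$ for relative entropy, $I$ for mutual information, and $\|\cdot\|\in[0,1]$ for total variation distance. Rotations are elements $\rho$ of $SO(d)$, and a uniform rotation has the Haar law.

\subsection{Stationary walk}
An \emph{isotropic walk} is a stationary sequence $(\xi_i)_{i\in\Z}$ of unit vectors whose law is invariant under rotating all steps by the same $\rho$. Its past is $\Pc=\xi(-\infty,0]$. We define
\begin{equation}
I_n=I(\Pc;\xi(0,n]),\qquad p_k=\P\big((0,k]\text{ is a contact}\big),\qquad \Ec_n=\sum_{k=2}^nk\,p_k,
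\end{equation}
and $D_n=D(\text{law of }\xi(0,n]\,\|\,\sigma^n)$.

Let $m_n=\mu^{-n}e^{-g\Nc_n}\sigma^n$, a measure of mass $a_n$. Let $P_n=m_n/a_n$ be the WSAW measure. Dropping contacts gives
\begin{equation}\label{eq:sub}
m_{n+k}\le m_n\otimes m_k .
\end{equation}

\begin{proposition}\label{prop:stat}
There is an isotropic walk with $I_n+\Ec_n\le(1+2/g)\log a_n$ for all $n$. If $a_n\le A$ for all $n$, then the law of $\xi(0,n]$ for this walk is at most $A^2m_n$.
\end{proposition}

\begin{proof}
For a law $Q$ of $n$ steps, let $F(Q)=D(Q\|\sigma^n)+gE_Q\Nc_n$. The Gibbs variational principle gives $F(Q)\ge-\log c_n$, with equality for $P_n$. The functional $F$ is non-negative and convex. It is lower semicontinuous because contacts are open conditions. Also, $F(Q)$ is at least the sum of $F$ over marginals on disjoint intervals. Using each residue class modulo $n$, we get
\[
\sum_{i=0}^{N-n}F\big(\text{law of $\xi(i,i+n]$ under }P_N\big)\le-n\log c_N .
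\]
Let $\P$ be a subsequential weak limit of $P_N$ seen from a uniform time. It is an isotropic walk. The values $F_n$ of $F$ on its $n$-step marginals satisfy $-\log c_n\le F_n\le-n\log\mu$. Now
\[
F_{l+n}-F_l-F_n=I\big(\xi(-l,0];\xi(0,n]\big)+g\,\E\,\#\{\text{contacts }(i,j]:-l\le i<0<j\le n\}.
\]
This is increasing in $l$, and its limit is at least $I_n+\frac g2\Ec_n$. Since $F_{jn}\le-jn\log\mu$ for every $j$, the limit is at most $-n\log\mu-F_n\le\log a_n$. This proves the first claim. The second holds for the marginals of $P_N$ by \eqref{eq:sub}, and it passes to the limit.
\end{proof}

\subsection{Three monotone quantities}
Fix an isotropic walk and $N\le\infty$ with $I_N<\infty$. Isotropy gives $D_1=0$. The chain rule gives $D_{n+1}-D_n\le I_1$ and $I_{n+1}-I_n\le I_1$. In particular, all finite marginals are absolutely continuous.

The identity $I(\xi(-l,0];\xi(0,n])=D_{l+n}-D_l-D_n$ is symmetric in $l,n$. So the reversed walk $(-\xi_{1-i})_i$ has the same $I_n$. For $l\le n$ we therefore have
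\begin{equation}\label{eq:markov}
I\big(\Pc;\xi(l,n]\mid\xi(0,l]\big)=I\big(\xi(-n,-l];\xi(0,\infty)\mid\xi(-l,0]\big)=I_n-I_l .
\end{equation}
We also define
\begin{equation}
\Phi_t=I(\Pc;X[t,N])\quad(t\le N),\qquad \Xi_t=I\big(\xi(0,t-5];X[t,t+N]\mid\Pc\big)\quad(t\ge5).
\end{equation}
Both involve the position $X_t$, and not only the later steps. The function $\Phi_t$ is decreasing, with values in $[0,I_N]$.

\begin{lemma}\label{lem:Xi}
We have $\Xi_t\le d\log t+11I_N+C$ with $C$ absolute. For $t-s\ge5$,
\begin{equation}\label{eq:Xi}
\Xi_t-\Xi_{t-s}=I\big(\xi(0,s];X[t,t+N]\mid\Pc\big)\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
The identity is the chain rule and stationarity. For the bound we may take $N<\infty$, by monotone convergence. Let $h_t$ be the differential entropy of $(X_t,\xi(t,t+N])$ given $\Pc$, relative to $dx\otimes\sigma^N$. Then $\Xi_t=h_t-h_5$. Since $|X_t|\le t$, we have $h_t\le d\log t+C-D_N$.

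Given $\Pc$, the law of $\xi(0,N+5]$ has mean relative entropy $D_{N+5}+I_{N+5}\le D_N+11I_N$ with respect to $\sigma^{N+5}$. Under $\sigma^{5}$, the position $X_5$ has a bounded density, because its characteristic function is $O(|k|^{-5/2})$. Data processing now gives $h_5\ge-C-D_N-11I_N$.
\end{proof}

\subsection{Pivot invariance}
The next lemma is where connectedness enters. Roughly, it says that a conditional law which can be read off from a sample cannot prefer a direction.

\begin{lemma}\label{lem:conn}
Let $Y_1,Y_2$ be finite tuples of bounded random vectors whose joint law is rotation invariant. Let $\Pc$ be a random variable with $I(\Pc;Y_1),I(\Pc;Y_2)<\infty$, and suppose
\[
I(Y_1;Y_2\mid\Pc),\quad I(\Pc;Y_1\mid Y_2),\quad I(\Pc;Y_2\mid Y_1)\ \le\ \eta .
\]
If $\lambda_i$ is the law of $Y_i$ given $\Pc$, then $\E\sup_\rho\|\rho\lambda_1-\lambda_1\|\le24\sqrt\eta$.
\end{lemma}

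\begin{proof}
Let $K_1(y)$ be the law of $Y_1$ given $Y_2=y$, and let $K_2(y)$ be the law of $Y_2$ given $Y_1=y$. Put
\[
\delta=\int\|K_1(y)-\lambda_1\|\,\lambda_2(dy)+\int\|K_2(y)-\lambda_2\|\,\lambda_1(dy).
\]
We compare both $K_1(Y_2)$ and $\lambda_1$ with the law of $Y_1$ given $(\Pc,Y_2)$, and likewise with the indices exchanged. Pinsker's inequality gives $\E\delta\le4\sqrt{\eta/2}\le3\sqrt\eta$.

Almost surely, each $\lambda_i$ is absolutely continuous with respect to the law of $Y_i$, which is rotation invariant. Fix such a value of $\Pc$. Then $d_i(\rho)=\|\rho\lambda_i-\lambda_i\|$ is continuous in $\rho$, since rotations act continuously on $L^1$. Also, for each $\rho$ we have $K_1(\rho y)=\rho K_1(y)$ for $\lambda_2$-almost every $y$. Hence $\int\|K_1(y)-\rho\lambda_1\|\,(\rho\lambda_2)(dy)\le\delta$.

We integrate the inequality $d_1(\rho)\le\|K_1(y)-\lambda_1\|+\|K_1(y)-\rho\lambda_1\|$ against $\lambda_2\wedge\rho\lambda_2$, which has mass $1-d_2(\rho)$. This gives $d_1(1-d_2)\le2\delta$. In the same way $d_2(1-d_1)\le2\delta$. So $d_*=\max\{d_1,d_2\}$ satisfies
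\[
d_*(\rho)\big(1-d_*(\rho)\big)\le2\delta\qquad\text{for all }\rho .
\]
If $\delta<1/8$, then $d_*$ never equals $1/2$. It vanishes at the identity and $SO(d)$ is connected, so $d_*<1/2$ and $d_*\le4\delta$. If $\delta\ge1/8$, then $d_*\le1\le8\delta$. In both cases $\sup d_1\le8\delta$.
\end{proof}

\begin{proposition}\label{prop:pivot}
Let $L\ge2$, $n\ge1$ and $Ln+5\le t\le N/2$. If $\lambda$ is the law of $X[n,Ln]$ given $\Pc$, then
\begin{equation}\label{eq:eta}
\E\sup_\rho\|\rho\lambda-\lambda\|\le24\sqrt\eta,\qquad \eta=(I_{2t}-I_n)+(\Phi_n-\Phi_t)+(\Xi_t-\Xi_{t-Ln}).
\end{equation}
\end{proposition}

\begin{proof}
We apply Lemma~\ref{lem:conn} to $Y_1=X[n,Ln]$ and $Y_2=X[t,2t]$. By \eqref{eq:Xi}, $I(Y_1;Y_2\mid\Pc)\le\Xi_t-\Xi_{t-Ln}$. Since $Y_2$ is a function of $Y_1$ and $\xi(Ln,2t]$, \eqref{eq:markov} gives
\[
I(\Pc;Y_2\mid Y_1)\le I\big(\Pc,X_n;\xi(Ln,2t]\mid\xi(n,Ln]\big)\le I_{2t}-I_n .
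\]
Finally, let $G=\xi(2t,N]$. The pair $(Y_2,G)$ is equivalent to $X[t,N]$, so
\begin{align*}
I(\Pc;Y_1\mid Y_2)&\le I(G;Y_1\mid Y_2)+I\big(\Pc;Y_1\mid X[t,N]\big)\\
&\le I\big(G;\xi(0,t]\mid\xi(t,2t]\big)+(\Phi_n-\Phi_t)\le(I_{2t}-I_t)+(\Phi_n-\Phi_t).\qedhere
\end{align*}
\end{proof}

Let $\eps_L(n)$ be the larger of the two values of the left-hand side of \eqref{eq:eta}, for the walk and for its reversal. Write $v_i=X_{in}-X_{(i-1)n}$.

\begin{corollary}\label{cor:pivot}
\begin{enumerate}
\item[(i)] Let $T,b\ge1$ and $W=\big(\xi(-bn,0],\,v_1,\dots,v_T,\,\xi(Tn,(T+b)n]\big)$. Applying independent uniform rotations to the $T+2$ components of $W$ changes its law by at most $(T+1)\eps_{T+b}(n)$.
\item[(ii)] If $n\ge5$, $M\ge2$ and $1/M+\eps_2(n)<1$, then
\[
\P(|v_1|\ge M|v_2|)\le\frac{\Xi_{2n}-\Xi_n+\log2}{-\log(1/M+\eps_2(n))}.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
(i) Let $0\le l<T$. By the definition of $\eps_{T+b}(n)$, applied at time $ln$, we may rotate $v_{l+1}$ and all later components together at a cost $\eps_{T+b}(n)$. By the reversed statement at time $Tn$, we may rotate all components except the last at the same cost. Global rotations cost nothing. Composing these moves, each with a uniform rotation, gives independent uniform rotations.

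(ii) Let $E$ be the event that the angle between $v_1$ and $X_{2n}$ is at most $\arcsin(1/M)$. It contains $\{|v_1|\ge M|v_2|\}$. Let $Q$ be the law of $(\Pc,v_1,X_{2n})$ with $v_1$ and $X_{2n}$ made independent given $\Pc$. Then $Q(E)\le1/M+\eps_2(n)$. By \eqref{eq:Xi}, $D(\P\|Q)=I(v_1;X_{2n}\mid\Pc)\le\Xi_{2n}-\Xi_n$. The claim follows from the entropy inequality $\P(E)\log(1/Q(E))\le D(\P\|Q)+\log2$.
\end{proof}

\section{Dimension two}\label{sec:2}
In this section, we prove the following statement about arbitrary isotropic walks. Together with Proposition~\ref{prop:stat}, it gives Theorem~\ref{thm:2}.

\begin{proposition}\label{prop:plane}
There are $\kappa_0>0$ and $N_0$, depending only on $r$, such that every isotropic walk in $\R^2$ satisfies $I_N+\Ec_N\ge\kappa_0\log N$ for all $N\ge N_0$.
\end{proposition}

We begin with the geometric input. We say that two polygonal paths \emph{touch} if they intersect (crossing model), or if they have vertices at distance less than $r$ (bead model).

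\begin{lemma}\label{lem:touch}
Let $M\ge1$ and $a/M\le b\le a$. In the bead model, assume also that $a\ge4M$. Let $\Gamma,\Gamma'$ be unit-step paths from $0$ that reach distances $a$ and $a/M$ from $0$, respectively. Let $S$ be the sum of two independent uniformly oriented vectors of lengths $a$ and $b$, and let $\rho$ be an independent uniform rotation. Then $\Gamma$ touches $S+\rho\Gamma'$ with probability at least $q=r^2/(5000M^2)$.
\end{lemma}

\begin{proof}
Let $\delta=a/(4M)$ and pick $z\in\Gamma$ with $|z|=a$. Follow $\Gamma$ from $z$ towards $0$ until it is first at distance $\delta$ from $z$, and call this arc $\gamma$. Let $\gamma'$ be $\Gamma'$ stopped at distance $\delta$ from $0$. The set $E=\gamma-\rho\gamma'$ lies within distance $2\delta$ of $z$. By Lemma~\ref{lem:area}, its mean area is at least $2\delta^2/\pi$. The paths intersect when $S\in E$.

In the bead model, every point of $E$ is within distance $1$ of a difference of two vertices. Among these differences, take a maximal $2$-separated set. The discs of radius $3$ around its points cover $E$. The discs of radius $r$ are disjoint, so their total area is at least $r^2/9$ times that of $E$. They lie within distance $2\delta+2\le4\delta$ of $z$, and the paths touch when $S$ is in one of them.

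Since $4\delta\le b$, Lemma~\ref{lem:dens}(i) shows that $S$ has density at least $1/(2\pi^2a^2)$ within distance $4\delta$ of $z$. In both models, the probability is thus at least $r^2/(144\pi^3M^2)\ge q$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:plane}]
Fix an absolute constant $M_0$ with $91/\log(M_0/2)\le1/100$. Let $M=M_0^3$, and let $q$ be as in Lemma~\ref{lem:touch}. We will choose a large multiple $K$ of $3$, and then $\kappa_0\le1/12$. Suppose that $N$ is large and $I_N+\Ec_N<\kappa_0\log N$. By Lemma~\ref{lem:Xi}, $\Xi_N\le3\log N$.

\smallskip\noindent\emph{Step 1: choice of scale.}
Choose $n\in[N^{1/3},N^{2/3}]$ at random, with probability proportional to $1/n$. Let $f$ be a monotone function on $[5,N]$ with total variation $V$. For fixed integers $l<l'$ and large $N$, the mean of $|f(l'n)-f(ln)|$ is at most $4V\log(l'/l)/\log N$.

Cut $[Kn,2Kn]$ into $K/3$ intervals of length $3n$. The right endpoint $t$ of one of them satisfies $\Xi_t-\Xi_{t-3n}\le\frac3K(\Xi_{2Kn}-\Xi_{Kn})$. With this $t$ and $L=3$, the quantity $\eta$ in \eqref{eq:eta} has mean at most $\bar\eta=8\kappa_0\log(4K)+27/K$. The means of $\Xi_{2n}-\Xi_n$ and $\Ec_{4n}-\Ec_n$ are at most $9$ and $6\kappa_0$. In the bead model, the mean of $\P(|X_n|\le4M)$ tends to $0$ as $N\to\infty$, by Lemma~\ref{lem:count}.

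By Markov's inequality, there is an $n$ such that, for both the walk and its reversal,
\begin{equation}\label{eq:good}
\eps_3(n)\le\eps:=24\sqrt{10\bar\eta},\qquad \Xi_{2n}-\Xi_n\le90,\qquad \Ec_{4n}-\Ec_n\le60\kappa_0,
\end{equation}
and, in the bead model, $\P(|X_n|\le4M)\le1/100$. We choose $K$ and then $\kappa_0$ so that $\eps\le1/M_0$ and $3\eps+60\kappa_0<q/4$.

\smallskip\noindent\emph{Step 2: comparable blocks.}
By Corollary~\ref{cor:pivot}(ii) for the walk and its reversal, the lengths $|v_0|,\dots,|v_3|$ are within a factor $M$ of each other, except with probability $6/100$. We also claim that
\begin{equation}\label{eq:outer}
\max\{|v_0|,|v_3|\}\ge\max\{|v_1|,|v_2|\}
\end{equation}
with probability at least $1/3$. Indeed, the longest of six consecutive vectors is at an end of one of the three windows of four consecutive vectors, and the claim follows by stationarity.

Let $G$ be the event that both of these properties hold and, in the bead model, that $|v_1|\ge4M$. Then $\P(G)\ge1/4$, and $G$ depends only on the four lengths.

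\smallskip\noindent\emph{Step 3: contacts.}
Apply independent uniform rotations to $\xi(-n,0]$, $v_1$, $v_2$ and $\xi(2n,3n]$. On $G$, the two outer paths then touch with conditional probability at least $q$. This is Lemma~\ref{lem:touch}, with $\Gamma$ the outer path that attains the maximum in \eqref{eq:outer}. By Corollary~\ref{cor:pivot}(i),
\[
\P\big(X[-n,0]\text{ touches }X[2n,3n]\big)\ge q/4-3\eps .
\]
By absolute continuity, intersecting segments of the two paths cross transversally almost surely. A union bound therefore shows that the left-hand side is at most $\sum_{k=2n}^{4n}kp_k\le60\kappa_0$. This contradicts our choice of constants.
\end{proof}

\section{Dimension three}\label{sec:3}
In this section, $d=3$ and we consider the bead model. Theorem~\ref{thm:3} follows from two propositions.

\begin{proposition}\label{prop:lower}
Suppose an isotropic walk has $I_\infty+\Ec_\infty<\infty$. Then there is no $\nu<2/3$ such that $\E\diam X[0,n]=O(n^\nu)$.
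\end{proposition}

\begin{proposition}\label{prop:upper}
If $\sup_na_n<\infty$, then there is $\nu<2/3$ such that $\int(\diam X[0,n])^4\,dm_n=O(n^{4\nu})$ along powers of $2$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:3}]
Suppose $a_n\le A$ for all $n$. The walk of Proposition~\ref{prop:stat} has $I_\infty+\Ec_\infty<\infty$, and its marginals are at most $A^2m_n$. Since the diameter is increasing in $n$, the two propositions contradict each other.
\end{proof}

\subsection{Lower bound on the size}
We use the following theorem of Berbee \cite{Berbee}; see also \cite[Section~4]{Bradley}. Suppose a stationary ergodic sequence has past and future whose joint law is not singular to the product of their laws. Then there is $p\ge1$ such that the $\sigma$-field of events invariant under the $p$-step shift consists of $p$ atoms, and conditionally on each atom the sequence of $p$-blocks is stationary and absolutely regular. Absolute regularity means that the past and the future after a gap $\ell$ become independent in total variation as $\ell\to\infty$.

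\begin{proof}[Proof of Proposition~\ref{prop:lower}]
\emph{Step 1: mixing and pivots.}
Take $N=\infty$ in Section~\ref{sec:pivot}. By Lemma~\ref{lem:Xi}, $\liminf_t(\Xi_t-\Xi_{t-Ln})=0$ for all $L$ and $n$. Since $I_n$ and $\Phi_n$ converge, Proposition~\ref{prop:pivot} gives $\eps_L(n)\to0$ as $n\to\infty$, for every $L$.

An event invariant under a power of the shift is almost surely determined by the past, and also by the future. So every finite shift-invariant partition has entropy at most $I_\infty$, and the invariant $\sigma$-field has an atom. Berbee's theorem applies to the walk conditioned on this atom. It gives a period $p$ and an event $\mathcal A$ such that $\P'=\P(\cdot\mid\mathcal A)$ is $p$-stationary and absolutely regular.

Rotations map atoms to atoms. Hence the continuous function $\rho\mapsto\P(\mathcal A\triangle\rho\mathcal A)$ takes at most two values, and it vanishes identically. Because $\mathcal A$ is determined by the past and by the future, the proof of Corollary~\ref{cor:pivot}(i) applies to $\P'$, with the error multiplied by $1/\P(\mathcal A)$. From now on we work under $\P'$. We write $\omega,\omega'$ for the position sequences of two independent copies.

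\smallskip\noindent\emph{Step 2: independent copies do not touch.}
Fix $q\ge4$ and $C_1$. Call $k=p2^j$ \emph{good} if $\Xi_{2k}-\Xi_k\le C_1$. We claim that, as $k\to\infty$ along good values,
\begin{equation}\label{eq:notouch}
\P'\otimes\P'\big(\omega[-qk,qk]\text{ touches }\omega'[3k,qk]\text{ or }\omega'[-qk,-3k]\big)\to0 .
\end{equation}
Let $v_i$ be the displacements over blocks of length $k$. By Lemma~\ref{lem:count}, $|v_1|\to\infty$ in probability. Let $\ell\to\infty$ so slowly that $\ell/|v_1|\to0$ in probability. Let $v_i'$ be the displacement of block $i$ with $\ell$ steps removed at each end. Any fixed number of the $v_i'$ are asymptotically independent and identically distributed.

Let $R$ be a median of $|v_1'|$. By Corollary~\ref{cor:pivot}(ii), $|v_1'|/|v_2'|$ is bounded in probability. By independence, $|v_1'|/R$ and $|v_1|/R$ are tight in $(0,\infty)$.

Let $\Gamma$ be a piece of $2qk$ steps, translated to end at $0$. Let $\Gamma'$ be an independent piece of $(q-3)k$ steps, starting at $0$. For $M\ge1$, put
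\[
\varphi_M=R^{-3}\vol\{x:|x|\le MR,\ \Gamma\text{ touches }x+\Gamma'\}.
\]
We first show that $\E\varphi_M\to0$. Choose $L$ so that $|v_1'|/R\in[2/L,L/2]$ with probability at least $1/2$. Take $T$ from Lemma~\ref{lem:dens}(iii). In a single copy of the walk, consider the $2qk$ steps before time $0$ and the $(q-3)k$ steps after time $Tk$. These two pieces and $v_1',\dots,v_T'$ are asymptotically independent. So, asymptotically independently of the pieces, there is an event of probability at least $2^{-T}$ on which $|v_i|/R\in[1/L,L]$ for all $i\le T$.

By Corollary~\ref{cor:pivot}(i) and Lemma~\ref{lem:dens}(iii), the two pieces touch with probability at least $c\,2^{-T}\E\varphi_M-o(1)$. On the other hand, this probability is at most $\P(\mathcal A)^{-1}\sum_{l\ge k}lp_l$, which tends to $0$. Hence $\E\varphi_M\to0$.

Each of the two events in \eqref{eq:notouch} has the form ``$\Gamma$ touches $x+\Gamma'$''. Here $x$ is $\pm(v_1+v_2+v_3)$, formed from the three blocks of $\omega'$ next to time $0$, plus a vector determined by $\Gamma$ and $\Gamma'$. By Corollary~\ref{cor:pivot}(i), at a cost $o(1)$ we may give $v_1,v_2,v_3$ independent uniform directions.

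By tightness, the three lengths exceed $R/M$ and $|x|\le MR$, outside an event whose probability is small when $M$ is large, uniformly in large $k$. By Lemma~\ref{lem:dens}(ii), the remaining probability is at most $M^3\E\varphi_M$. Letting $k\to\infty$ and then $M\to\infty$ proves \eqref{eq:notouch}.

\smallskip\noindent\emph{Step 3: entropy of the difference.}
Let $n$ be a multiple of $p$, and let $U,V$ be independent and uniform on $\{0,p,\dots,n-p\}$. Tile $\R^3$ by cubes of diameter $r/2$, and let $Z$ be the cube containing $\omega_U-\omega'_V$. Consider the conditional Shannon entropy
\[
\Delta_n=H(U,V\mid Z,\omega,\omega')=2\log(n/p)-H(Z\mid\omega,\omega').
\]
If $\E\diam X[0,n]=O(n^\nu)$, then counting cubes gives
\begin{equation}\label{eq:Delta}
\Delta_n\ge(2-3\nu)\log n-O(1).
\end{equation}

Let $n=qk$, and let $B$ record which blocks of length $k$ contain $U$ and $V$. A cube meets at most $8$ cubes of a translated tiling. So by stationarity, $H(U,V\mid B,Z,\omega,\omega')\le\Delta_k+\log8$.

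Let $F$ be the event that some pair $(U',V')$ gives the same cube as $(U,V)$ and has $|U'-U|\ge3k$ or $|V'-V|\ge3k$. By stationarity and symmetry, the probability $\pi_k$ of $F$ is at most twice the probability in \eqref{eq:notouch}. Given $(Z,\omega,\omega')$ and $F^c$, there are at most $49$ possible values of $B$. Therefore, with $C$ absolute,
\begin{equation}\label{eq:rec}
\Delta_{qk}\le\Delta_k+C+2\pi_k\log q .
\end{equation}

By Lemma~\ref{lem:Xi}, for large $J$ at most a fraction $3/C_1$ of the scales $k=p2^j$ with $j\le J$ fail to be good. Let $q=2^i$, and sum \eqref{eq:rec} over the residue class of $j$ modulo $i$ with the fewest failures. Since $\pi_k\to0$ along good scales, we get
\[
\liminf_{n\to\infty}\frac{\Delta_n}{\log n}\le\frac{C}{\log q}+\frac6{C_1}.
\]
As $q$ and $C_1$ are arbitrary, \eqref{eq:Delta} forces $\nu\ge2/3$.
\end{proof}

\subsection{Upper bound on the size}
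In this section, we assume $a_n\le A$ for all $n$ and prove Proposition~\ref{prop:upper}. Constants $C$ depend only on $A$, and \emph{dyadic} means a power of $2$. We use \eqref{eq:sub} freely. Define
\[
S_k=\int|X_k|^2\,dm_k,\qquad Q_k=\int(\diam X[0,k])^4\,dm_k .
\]
The two lemmas below assume that $n$ is dyadic, $\nu\in[0.665,2/3]$, and
\begin{equation}\label{eq:env}
S_k\le R_k^2\quad\text{for all dyadic }k\le n,\qquad\text{where }R_k=R_1k^\nu,\ R_1\ge1 .
\end{equation}

\begin{lemma}\label{lem:four}
Under \eqref{eq:env}, $Q_k\le CR_k^4$ for all dyadic $k\le n$.
\end{lemma}

\begin{proof}
Consider $l$ blocks of length $k$, with diameters $d_i$ and displacements $v_i$. Their union has diameter at most
\begin{equation}\label{eq:diam}
2\max_id_i+\sum_i|v_i|\le3\max_id_i+l\max_{i\ne j}\sqrt{|v_i||v_j|}.
\end{equation}
Hence $Q_{lk}\le ClQ_k+Cl^6S_k^2$. Since $R_{lk}^4\ge l^2R_k^4$, a large dyadic $l$ gives $Q_{lk}/R_{lk}^4\le\frac12Q_k/R_k^4+C$. Also $Q_k\le Al^4$ for $k\le l$. The claim follows by induction.
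\end{proof}

Next we show that the walks are thin. Define
\[
V_n=\iint\vol\{x:\omega\text{ touches }x+\omega'\}\,m_n(d\omega)\,m_n(d\omega').
\]

\begin{lemma}\label{lem:thin}
For every $\eps>0$ there are $\nu_0<2/3$ and $n_0$ such that \eqref{eq:env}, with $\nu\ge\nu_0$ and $n\ge n_0$, implies $V_n\le\eps R_n^3$.
\end{lemma}

\begin{proof}
We show that, at some smaller scale $k$, a typical block has diameter much less than $R_k$. Let $J$ be large and let $k_j=2^{-J-j}n$ for $0\le j\le J$. Sample the walk from $P_n$, and make it stand still outside $[0,n]$. Let $T$ be independent and uniform on $[k_0,n-k_0]$. Define
\[
w_j^+=\frac{X_{T+k_j}-X_T}{R_{k_j}},\qquad w_j^-=\frac{X_T-X_{T-k_j}}{R_{k_j}},\qquad F=\frac1J\sum_{j=1}^Jw_j^-\cdot w_j^+ .
\]
By Lemma~\ref{lem:four}, these vectors have bounded fourth moments, uniformly in the value of $T$. Shifting $T$ by at most $k_0$ therefore changes the expectations below by $O(2^{-J})$.

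Let $j<j'$, and let $\ell\in[k_{j'},k_j]$ be dyadic and within a factor $2$ of $\sqrt{k_jk_{j'}}$. We average $\E[w_j^+\cdot w_{j'}^+]$ over shifts of $T$ by the multiples of $k_{j'}$ in $[0,\ell)$. In $L^2$, the shifts change $w_j^+$ by $O((\ell/k_j)^\nu)$. The average of the shifted $w_{j'}^+$ telescopes and has norm $O((k_{j'}/\ell)^{1-\nu})$. Thus
\begin{equation}\label{eq:cross}
|\E[w_j^+\cdot w_{j'}^+]|\le C2^{-|j-j'|/6}.
\end{equation}

Let $Q$ be the joint law of $\xi(T-k_0,T]$ and $\xi(T,T+k_0]$, and let $Q^\times$ be the product of its marginals. By isotropy and \eqref{eq:cross},
\[
\E_{Q^\times}F^2=\frac1{3J^2}\sum_{j,j'}\E[w_j^-\cdot w_{j'}^-]\,\E[w_j^+\cdot w_{j'}^+]\le\frac CJ .
\]
We have $Q\le A^2m_{k_0}\otimes m_{k_0}$. Each marginal gives mass at most $A\delta$ to the set where its density with respect to $m_{k_0}$ is below $\delta$. So $Q(E)\le2A\delta+A^2\delta^{-2}Q^\times(E)$ for every event $E$ and every $\delta>0$. Since $\E F^2\le C$, it follows that $\E|F|\to0$ as $J\to\infty$, uniformly in $n$, $\nu$ and $R_1$.

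Put $s_j=\E|w_j^+|^2$. Expanding $|w_j^-+w_j^+|^2$ gives
\[
2^{2\nu}s_{j-1}=2s_j+2\,\E[w_j^-\cdot w_j^+]+O(2^{-J}).
\]
We average over $j$ and use $2^{2\nu}-2\ge1/2$. This shows that the average of the $s_j$ tends to $0$. So there is $j\in[J/2,J]$ with $s_j=o(1)$ as $J\to\infty$. Let $i\le J/2$ and $k=2^ik_j$. The first bound in \eqref{eq:diam} gives
\[
\E\diam X[T,T+k]/R_k\le C2^{i(1/4-\nu)}+2^i(s_j+C2^{-J})^{1/2}.
\]
Given $\eta>0$, we choose $i$ and then $J$ large. Interpolating with the fourth moment, we obtain $\E(\diam X[T,T+k])^3\le\eta R_k^3$, and we may also assume $2^{-J}\le\eta$.

By averaging over the offset, we can cover $[0,n]$ by at most $2n/k$ intervals of length $k$ whose expected cubed diameters sum to at most $C\eta(n/k)R_k^3$. For two blocks of diameters $d_1,d_2$, the translations that make them touch lie in a ball of radius $d_1+d_2+1$. Hence
\[
V_n\le C(n/k)^2(\eta R_k^3+1)\le C\eta\,2^{2J(2-3\nu)}R_n^3+C16^J .
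\]
We choose $\eta$ small, then $\nu_0$ with $2J(2-3\nu_0)\le1$, and then $n_0$ large. Since $R_n\ge n^\nu$, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
We will choose a large dyadic $K$, then a small $\eps$, and then $\nu\in[0.665,2/3)$ with $\nu\ge\nu_0(\eps)$. By Lemma~\ref{lem:four}, it suffices to show that $S_k/k^{2\nu}$ is bounded over dyadic $k$.

Suppose not. Then there are arbitrarily large dyadic $n$ such that $Kn$ is a record of this sequence. Define $R_1$ by $S_{Kn}=R_{Kn}^2$. Then \eqref{eq:env} holds, since $S_1\ge1$. With $R=R_n$,
\begin{equation}\label{eq:record}
S_{Kn}=K^{2\nu}R^2\ge K^{1.33}R^2 .
\end{equation}
Cut a walk of $Kn$ steps into $K$ blocks, with displacements $v_1,\dots,v_K$. Call block $i$ \emph{fast} if $|v_i|\ge R/K$. The other blocks contribute at most $R$ to $|X_{Kn}|$.

\smallskip\noindent\emph{Step 1: removing distant contacts.}
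Call a contact \emph{distant} if at least three fast blocks lie strictly between the blocks containing its first and last steps. For a walk made of $l\le K$ blocks, define $\tilde m$ like $m_{ln}$, but without penalizing distant contacts. Then $m_{ln}\le\tilde m\le m_n^{\otimes l}$.

Under $m_n^{\otimes l}$, the blocks have independent uniform orientations. By Lemma~\ref{lem:dens}(ii) and Lemma~\ref{lem:thin}, the walks with a distant contact have mass at most $K^2A^K(K/R)^3V_n\le K^5A^K\eps$. Outside this set, $\tilde m$ and $m_{ln}$ agree. We use the Cauchy--Schwarz inequality and Lemma~\ref{lem:four} on this set. If $\eps$ is small in terms of $K$, then for all $l\le K$, all blocks $i,j$, and all sets $\mathcal I$ of blocks,
\begin{equation}\label{eq:tilde}
\int d\tilde m\le2A,\quad \int|v_i|\,d\tilde m\le CR,\quad \int|v_i||v_j|\,d\tilde m\le CR^2,\quad \int\Big(\sum_{i\in\mathcal I}|v_i|^4\Big)^{1/2}d\tilde m\le C|\mathcal I|^{1/2}R^2 .
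\end{equation}
It is important that $C$ does not depend on $K$.

Place a \emph{joint} at the end of every third fast block. We estimate $\int v_i\cdot v_j\,d\tilde m$, restricted to the event that $i<j$ are both fast. Let $h=j-i$, and let $k$ be the number of joints between the two blocks.

\smallskip\noindent\emph{Step 2: pairs with $k\ge h^{11/20}$.}
Fix $k$ and the positions of these joints, for which there are at most $\binom hk$ choices. The joints cut the walk into pieces $0,\dots,k$. Every inner piece contains three fast blocks, so only neighbouring pieces interact. Thus $\tilde m$ is the product of the measures $\tilde m$ of the pieces, multiplied by $W_1\cdots W_k$. Here $W_l\in[0,1]$ is the weight of the penalized contacts between pieces $l-1$ and $l$.

Rotate piece $l$ by $\rho_1\cdots\rho_l$, where the $\rho_l$ are independent and uniform. This preserves the product measure and the joints. After the rotation, $W_l$ depends on the rotations only through $\rho_l$. Let
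\[
u_l=\int W_l\,d\rho_l,\qquad M_l=\int\rho_lW_l\,d\rho_l .
\]
Averaging $(v_i\cdot v_j)\prod_lW_l$ gives $v_i\cdot M_1\cdots M_kv_j$. For unit vectors $x,y\in\R^3$, the product $x\cdot\rho y$ is uniform on $[-1,1]$. Since $0\le W_l\le1$, the operator norm of $M_l$ is at most $\frac12\int_{1-2u_l}^1t\,dt=u_l(1-u_l)$. We must therefore integrate $|v_i||v_j|\prod_lu_l(1-u_l)$ against the product measure.

Let $\Lambda=4eA$. Where $\sum_lu_l\ge k^2/(\Lambda h)$, we have $\prod_l(1-u_l)\le\exp(-h^{1/10}/\Lambda)$. The remaining factor, integrated and summed over $k$ and the positions, is at most $\int|v_i||v_j|\,d\tilde m\le CR^2$.

Where $\sum_lu_l<k^2/(\Lambda h)$, the arithmetic--geometric mean inequality gives $\prod_lu_l\le(k/(\Lambda h))^k$. By \eqref{eq:tilde} for each piece, this part contributes at most
\[
\binom hk\Big(\frac k{\Lambda h}\Big)^k(2A)^{k-1}CR^2\le C2^{-k}R^2 .
\]
Both bounds are summable, over $h$ and over $k\ge h^{11/20}$. So these pairs contribute at most $CKR^2$ in total.

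\smallskip\noindent\emph{Step 3: pairs with $k<h^{11/20}$.}
For such a pair, the interval $[i,j]$ contains at most $6h^{11/20}$ fast blocks. Let $\ell$ be dyadic with $\ell\le h<2\ell$. Then $[i,j]$ contains a multiple $z$ of $\ell$. Both $i$ and $j$ lie in the set $\mathcal F_z$ formed by the $12\ell^{11/20}$ fast blocks nearest to $z$ on each side, within distance $2\ell$. By H\"older's inequality,
\[
\Big(\sum_{i\in\mathcal F_z}|v_i|\Big)^2\le C\ell^{33/40}\Big(\sum_{|i-z|\le2\ell}|v_i|^4\Big)^{1/2}.
\]
By \eqref{eq:tilde}, the integral of this is at most $C\ell^{53/40}R^2$. There are at most $K/\ell$ values of $z$. Summing over dyadic $\ell\le K$, these pairs contribute at most $CK^{53/40}R^2$.

The diagonal terms contribute at most $CKR^2$. Adding the contributions and the blocks that are not fast, we obtain
\[
S_{Kn}\le\int|X_{Kn}|^2\,d\tilde m\le CK^{53/40}R^2 .
\]
Since $53/40=1.325$, this contradicts \eqref{eq:record} when $K$ is large. This completes the proof.
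\end{proof}

\begin{appendices}
\section{Elementary lemmas}\label{app}

The first lemma is a quantitative form of a known fact about sums of planar continua; see \cite{BJJ}.

\begin{lemma}\label{lem:area}
Let $\gamma,\gamma':[0,1]\to\R^2$ be continuous, with displacements $x$ and $y$. Then the set $\{\gamma(s)-\gamma'(t):s,t\in[0,1]\}$ has area at least $|\det(x,y)|$.
\end{lemma}

\begin{proof}
We may assume $\det(x,y)\neq0$. Extend the curves by $\gamma(s+1)=\gamma(s)+x$ and $\gamma'(t+1)=\gamma'(t)+y$. The map $(s,t)\mapsto\gamma(s)-\gamma'(t)$ stays at bounded distance from an invertible linear map. By Brouwer's fixed point theorem, it is onto $\R^2$. So the translates of the set by $\Z x+\Z y$ cover the plane.
\end{proof}

\begin{lemma}\label{lem:dens}
Consider sums of independent, uniformly oriented vectors of fixed lengths.
\begin{enumerate}
\item[(i)] In $\R^2$, for lengths $a\ge b$, the density is at least $1/(2\pi^2ab)$ on $\{a-b<|x|<a+b\}$.
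\item[(ii)] In $\R^3$, for three lengths at least $a$, the density is at most $1/(8\pi a^3)$.
\item[(iii)] In $\R^3$, for all $L,M\ge1$ there are $T$ and $c>0$ such that, for any $T$ lengths in $[1/L,L]$, the density is at least $c$ on $\{|x|\le M\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For two vectors, $|x|^2=a^2+b^2+2ab\cos\theta$, where $\theta$ is the angle between them. On $\{a-b<|x|<a+b\}$, the density is therefore
\[
\frac1{\pi^2\sqrt{4a^2b^2-(|x|^2-a^2-b^2)^2}}\quad(d=2),\qquad\qquad\frac1{8\pi ab|x|}\quad(d=3).
\]
This gives (i). By Newton's theorem, the average of $1/|x|$ over a sphere of radius at least $a$ is at most $1/a$. This gives (ii).

For (iii), take $T$ even and group the vectors in pairs. Each pair has density at least $1/(16\pi L^3)$ on every ball of radius $1/L$ centred on a sphere whose radius is the larger length of the pair. If $T/(2L)\ge M+2L$, then every $x$ with $|x|\le M$ is a sum of $T/2$ points, one on each of these spheres. Convolving the corresponding balls gives the claim.
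\end{proof}

\begin{lemma}\label{lem:count}
For the bead model, every isotropic walk satisfies
\[
\sum_{k\le N/2}\P(|X_k|\le L)\le C(L,r)\Big(1+\sum_{k\le N}p_k\Big).
\]
\end{lemma}

\begin{proof}
Tile space by cubes of diameter $r/2$, and let $n_B$ be the number of points of $X[0,N]$ in the cube $B$. By the Cauchy--Schwarz inequality, the number of ordered pairs at distance at most $L$ is at most $C(L,r)\sum_Bn_B^2$. The sum $\sum_Bn_B^2$ is at most the number of ordered pairs at distance less than $r$. Taking expectations and dividing by $N$ gives the claim.
\end{proof}
\end{appendices}

\end{document}
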